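\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\bD}{\mathbf D}
\newcommand{\Oh}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\e}{\varepsilon}
\newcommand{\PR}{\mathrm P_{\R}}
\newcommand{\NPR}{\mathrm{NP}_{\R}}
\newcommand{\PHR}{\mathrm{PH}_{\R}}
\newcommand{\CPR}{\#\mathrm P_{\R}}
\newcommand{\CH}{\mathrm{CH}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ph}{ph}
\DeclareMathOperator{\TaQ}{TaQ}
\DeclareMathOperator{\Nm}{Norm}
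\DeclareMathOperator{\Per}{Per}
\title{\LARGE\bf A Constant-Depth Algorithm for Zero Counting:\\
Quantifiers and the Permanent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
{\small {\bf Abstract.}
We show that the real zeros of a polynomial system can be counted in
constant depth. An arithmetic circuit of bounded depth evaluates a fixed
list of polynomials in the coefficients, and a threshold circuit of
bounded depth obtains the count from their signs. The answer is exact for
arbitrary real coefficients. The size is $(n\bD)^{\Oh(n^2)}$ for $n$
equations of degree $\bD$ and involves no condition number; in one
variable it is polynomial. The construction can be iterated, which has
two consequences. First, every level of the real polynomial hierarchy,
with integer data, lies in the counting hierarchy. Second, if the
permanent has constant-free circuits of polynomial size, then zero
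counting and all problems in $\CPR$ and $\PHR$ have algebraic circuits of
polynomial size. Likewise, $\PR\neq\NPR$ implies that the permanent has no
uniform constant-free circuits of polynomial size.}
\end{quote}

\section{Introduction}

Counting the real solutions of a system of polynomial equations is
complete for Meer's class $\CPR$~\cite{Meer,BC}. The problem contains both
the $\NPR$-complete question of feasibility and the
$\#\mathrm P$-complete problems of discrete counting. It is natural to ask
how much harder than discrete counting it is. This bears on the relation
between the two algebraic forms of the P versus NP problem: the conjecture
$\PR\ne\NPR$ of Blum, Shub and Smale~\cite{BCSS} and Valiant's conjecture
that the permanent is hard~\cite{Val}.

In one variable, real zeros are counted by Sturm's algorithm. In several,
the critical point method does it in singly exponential
time~\cite{GV,Ren,BPR}. The parallel versions of these
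algorithms~\cite{BKR,Ren} compute determinants of large order. They take
time $\Oh(\log^2\bD)$ for one polynomial of degree $\bD$, and they place
the general problem in polynomial space. Accordingly, Koiran and
Perifel~\cite{KP09} obtained small circuits for $\NPR$ from the hypothesis
that all polynomials with coefficients computable in polynomial space are
easy to evaluate. This is not known to follow from the easiness of the
permanent. Cucker, Krick, Malajovich and Wschebor~\cite{CKMW} avoid large
matrices by running small independent tests on a grid. Their algorithm
works in finite precision, but its parallel time
$\Oh(n^2\log^3(n\bD\kappa(f)))$ depends on a condition number $\kappa(f)$,
and it need not halt when $\kappa(f)=\infty$.

Determinants have recently been removed from several other problems.
Andrews and Wigderson~\cite{AW} computed univariate resultants and
greatest common divisors in constant depth. Andrews, Garg and
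Schost~\cite{AGS} treated the multivariate resultant and placed complex
feasibility in the counting hierarchy $\CH$; see also~\cite{AGOS}. In
October 2026 the existential theory of the reals was placed in $\CH$
in~\cite{OAI} and by Meiburg~\cite{Mei}. The first of these papers also
decides sentences with two blocks of quantifiers, and the second also
treats Euler characteristics and counting. These theorems on real
sentences concern integer data, for which distinct zeros are separated by
a computable distance. With real data no such distance exists. Yet real
data are what the Blum--Shub--Smale model provides, and what an inner
block of quantifiers receives from the outer ones. Our purpose is to count
zeros in constant depth with no separation bound at all.
\smallskip

Let $f=(f_1,\dots,f_n)$ be a system of real forms in $n+1$ variables, of
degrees at most $\bD\ge2$. As in~\cite{CKMW}, let
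$\#_\R(f)\in\N\cup\{\infty\}$ be half the number of its zeros on the sphere
$S^n$. We write $\PHR$ for the polynomial hierarchy over the
reals~\cite{BCSS}. A \emph{shallow algorithm} has two stages: a uniform
arithmetic circuit of bounded depth evaluates some polynomials at the
input, and a uniform threshold circuit of bounded depth reads their signs
and produces the output. Section~\ref{sec:prel} has the precise
definition. An arithmetic circuit is \emph{constant-free} if its only
constants are $0,\pm1$. An \emph{algebraic circuit} has arithmetic gates
and sign gates of bounded fan-in. We prove the following.

\begin{theorem}\label{th:main}
\mbox{}
\begin{description}
\item[(1)]
There is a shallow algorithm of size $(n\bD)^{\Oh(n^2)}$ which returns
$\#_\R(f)$ for every $f$. With bounded fan-in it takes parallel time
$\Oh(n^2\log(n\bD))$. For fixed $n$ the size is polynomial in $\bD$ and
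the parallel time is $\Oh(\log\bD)$.
\item[(2)]
Every function in $\CPR$ and every set in $\PHR$ is computed, on inputs of
length $m$, by a shallow algorithm of size $2^{m^{\Oh(1)}}$.
\item[(3)]
For each fixed $\omega$, the truth of real sentences with integer
coefficients and $\omega$ blocks of quantifiers is decidable in $\CH$. The
number of real solutions of a formula with $\omega$ blocks is computable
in $\CH$ as well.
\item[(4)]
Suppose the permanent has constant-free circuits of polynomial size. Then
$\#_\R(f)$, every function in $\CPR$ and every set in $\PHR$ have
algebraic circuits of polynomial size. If the circuits for the permanent
can be constructed in polynomial time, then all these problems are
solvable in polynomial time over $\R$; in particular $\PR=\NPR=\PHR$.
\end{description}
\end{theorem}

In (2) and (4) the real constants of the machine defining a problem, if
there are any, are supplied as additional inputs.

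\begin{remark}
{\bf (i)} As far as we know, (1) is new for real data already when $n=1$,
and so are (2) and (4). Part~(3) is known for sentences with at most two
blocks~\cite{OAI,Mei}, and counting without quantifiers is addressed
in~\cite{Mei}. The contribution of (3) is the passage to all levels.

\noindent{\bf (ii)} Three things are not claimed. The size in (1) is
larger than the best sequential bound $(n\bD)^{\Oh(n)}$. The algorithm is
exact, and we assert nothing about its behavior under round-off. The level
of $\CH$ obtained in (3) depends on $\omega$.

\noindent{\bf (iii)} The main new ingredient is a formula for the number
of real zeros. It is an average of \emph{phase sums}
$\sum_z H(z)/|H(z)|$ over all complex zeros $z$, where $H$ runs over a
short list of products of derivatives. A phase sum is not a rational
function of the data, but we show that it can be approximated from signs
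alone. The remaining tools are borrowed, and are credited where they
appear.
\end{remark}

Section~\ref{sec:prel} fixes the model and collects three constructions.
Sections~\ref{sec:sector} and~\ref{sec:phase} contain the two results on
which the formula above rests. The algorithm is assembled in
Section~\ref{sec:real}, where parts (1) and (2) are proved. Parts (3) and
(4) are proved in Section~\ref{sec:int}.

\section{Preliminaries}\label{sec:prel}

\subsection{Circuits}

Logarithms are to the base $2$. Circuits come in families indexed by a
fixed number of integer parameters, and $L\geq 2$ denotes a function of
the parameters which bounds each of them. A family is \emph{shallow of
size $L$} if its depth is bounded by a constant, it has at most $L$ gates,
the gates have names of $\Oh(\log L)$ bits, and the type of a gate and the
presence of a wire can be decided from the parameters and the names in
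time $(\log L)^{\Oh(1)}$.

A \emph{threshold circuit} has Boolean constants, negations, and majority
gates of unbounded fan-in. A shallow \emph{arithmetic circuit} has sums
and products of unbounded fan-in, and rational constants. We require the
numerators and denominators of its constants to be the outputs of a
shallow threshold circuit of size $L$ without inputs. The polynomials it
computes have degree $L^{\Oh(1)}$. We use two standard facts.

\begin{description}
\item[(F1)]
Iterated sums and products of integers, division, comparison and sorting
have shallow threshold circuits of polynomial size~\cite{HAB}. Hence a
shallow arithmetic circuit of size $L$ is simulated, on rational inputs of
at most $L$ bits, by a shallow threshold circuit of size $L^{\Oh(1)}$.
\item[(F2)]
The output bits of a shallow threshold circuit of size $2^{m^{\Oh(1)}}$,
on inputs of length $m^{\Oh(1)}$, are computable in
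$\CH=\mathrm{PP}\cup\mathrm{PP}^{\mathrm{PP}}\cup\cdots$. Indeed, each
layer is a PP computation with an oracle for the earlier layers
(cf.~\cite{ABKM}).
\end{description}

\begin{definition}
A \emph{shallow algorithm of size $L$} on $\R^m$ consists of a shallow
arithmetic circuit and a shallow threshold circuit, both of size $L$. The
first computes polynomials $p_j\in\Q[X_1,\dots,X_m]$, called the
\emph{tests}. The output at $x\in\R^m$ is the output of the second on the
vector $(\sign p_j(x))_j$, with signs in $\{-1,0,1\}$.
\end{definition}

Shallow algorithms can be run in parallel, fed with the outputs of a
shallow arithmetic circuit, and followed by a shallow threshold circuit.
All our circuits are given by expressions with a bounded number of nested
sums and products, whose ranges are computable in time
$(\log L)^{\Oh(1)}$, and their uniformity is read from these expressions.
Constants implied by $\Oh$ may depend on the depth of the circuits in the
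hypothesis of a statement.

\subsection{Coefficients, limits and norms}

Throughout, $Y=(Y_1,\dots,Y_k)$, and polynomials in $Y$ may depend on
further inputs.

\begin{lemma}\label{lem:coef}
Let $F$ be computed by a shallow arithmetic circuit of size $L$ and have
degree at most $\Delta\ge2$ in $Y$. Then its coefficients with respect to
$Y$ are computed by a shallow circuit of size $(L\Delta^k)^{\Oh(1)}$.
\end{lemma}

\begin{proof}
Use Lagrange interpolation on $\{0,\dots,\Delta\}^k$. The constants are
admissible by (F1), since the coefficients of a product $\prod_l(T+l)$ can
be read from its value at a large power of~$2$.
\end{proof}

\begin{lemma}\label{lem:lim}
Given a shallow algorithm of size $L$ with inputs $(x,\e)$, there is one
of size $L^{\Oh(1)}$ which returns at $x$ what the former returns at
$(x,\e)$ for all sufficiently small $\e>0$. The same holds with ``large''
in place of ``small''.
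\end{lemma}

\begin{proof}
Take as tests the coefficients in $\e$ of the old tests. For small $\e$
the sign of an old test is that of its lowest nonzero coefficient, and for
large $\e$ that of its highest.
\end{proof}

A \emph{monic system of degree $d\ge2$} is a system $g_i=Y_i^d-q_i(Y)$,
$1\le i\le k$, where the $q_i$ are real polynomials of degree less than
$d$. It has no zeros at infinity, so it has $N=d^k$ zeros
$z_1,\dots,z_N\in\C^k$, listed with multiplicities. The list is invariant
under conjugation. Put $\Nm(F)=\prod_\nu F(z_\nu)$. The next lemma uses
the method of~\cite{AW}; general resultants are treated in~\cite{AGS}.

\begin{lemma}\label{lem:norm}
For $F$ as in Lemma~\ref{lem:coef}, $\Nm(F)$ is computed from the
coefficients of $g$ and the other inputs of $F$ by a shallow circuit of
size $(L\Delta^kd^{k^2})^{\Oh(1)}$.
\end{lemma}

\begin{proof}
Let $J$ be the Jacobian determinant of $g$, written as a sum of $k!$
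products. For a polynomial $G$, the sum $\sum_\nu G(z_\nu)$ is the global
residue of $GJ$. By~\cite{CDS} it equals the coefficient of
$(Y_1\cdots Y_k)^{-1}$ in
\[
  G\,J\,\prod_{i=1}^k\ \sum_{j_i\ge0}q_i^{\,j_i}\,Y_i^{-d(j_i+1)}.
\]
The term indexed by $(j_1,\dots,j_k)$ has total degree at most
$\deg G-k-\sum j_i$, so the sums may be cut at $j_i=\deg G$. After
clearing the negative powers, Lemma~\ref{lem:coef} gives the power sums
$\pi_l=\sum_\nu F(z_\nu)^l$, $l\le N$, within the stated size. By Newton's
identities, $\Nm(F)$ is the coefficient of $T^N$ in
$\sum_{r=0}^N\frac1{r!}\bigl(\sum_{l=1}^N(-1)^{l-1}\pi_lT^l/l\bigr)^r$.
\end{proof}

\section{The sector Lemma}\label{sec:sector}

A nonreal zero may be arbitrarily close to the real axis. The value of
some derivative at that zero, however, makes a definite angle with the
axis.

\begin{lemma}\label{lem:sector}
Let $P\in\R[T]$ be nonzero and let $z\in\C\setminus\R$ be a zero of $P$.
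Then for some $j\le\deg P$,
\[
  |\mathrm{Im}\,P^{(j)}(z)|>\tfrac13\,|\mathrm{Re}\,P^{(j)}(z)|.
\]
\end{lemma}

\begin{proof}
Write $z=x+iy$ and $c_j=y^jP^{(j)}(x)\in\R$. Taylor's formula gives
\[
  y^jP^{(j)}(z)=\sum_{l\ge0}\frac{i^l}{l!}\,c_{j+l}.
\]
If $|c_j|\ge2|c_{j+1}|$ for all $j$, then $c_0\ne0$ and
$|P(z)|\ge(2-e^{1/2})|c_0|>0$, which is false. So there is a largest $j$
with $|c_j|<2|c_{j+1}|$. For this $j$ we have $c_{j+1}\neq0$ and
$|c_{j+l}|\le2^{1-l}|c_{j+1}|$ for all $l\ge0$. The imaginary part of the
sum therefore has absolute value at least
$(2-2\sinh\frac12)|c_{j+1}|>0.95\,|c_{j+1}|$. The real part has absolute
value at most $2\cosh\frac12\,|c_{j+1}|<2.26\,|c_{j+1}|$.
\end{proof}

We do not know which derivative to look at, so we will multiply powers of
all of them and average over the exponents. The following lemma provides
few exponent vectors that suffice. It adapts to the torus the small-bias
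construction of Naor and Naor~\cite{NN}, with the expander-walk
amplification described in~\cite{TS}.

\begin{lemma}\label{lem:bias}
Let $s,R\ge2$ be integers. There is a list $\cA$ of $(sR)^{\Oh(1)}$
vectors in $\N^s$, with entries $\Oh(\log s\log R)$, each entry computable
in time $(\log sR)^{\Oh(1)}$, such that
\[
  \Bigl|\frac1{|\cA|}\sum_{a\in\cA}e^{i\langle a,\theta\rangle}\Bigr|
  \le\frac1R
  \qquad\mbox{for all $\theta\in[-\pi,\pi]^s$ with
  $\|\theta\|_\infty\ge\tfrac12$.}
\]
\end{lemma}

\begin{proof}
{\bf Step 1.} Let $t$ be least with $2^t\ge40s$. The values of a random
polynomial of degree at most $3$ over $\F_{2^{t+1}}$ at $s$ distinct
points are $4$-wise independent uniform strings $v_1,\dots,v_s$ of $t+1$
bits. For $0\le j\le t$ define $\xi^{j}\in\{-1,0,1\}^s$ as follows. If the
first $j$ bits of $v_l$ vanish, $\xi^j_l=\pm1$ according to its last bit.
Otherwise $\xi^j_l=0$. Put $X_j=\langle\xi^j,\theta\rangle$ and
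$w_j=2^{-j}\|\theta\|_2^2$. Then $\E X_j^2=w_j$ and
$\E X_j^4\le\pi^2w_j+3w_j^2$. Since $\frac14\le\|\theta\|_2^2\le\pi^2s$,
some $j$ has $\frac18<w_j\le\frac14$. For this $j$, from
$1-\cos X\ge X^2/2-X^4/24$ we get
\[
  \E(1-\cos X_j)\ge\frac{w_j(12-\pi^2-3w_j)}{24}>\frac1{150}.
\]

\noindent{\bf Step 2.} Let $b=\sum_{l=0}^t\epsilon_l\xi^l$, where the
$\epsilon_l\in\{0,1\}$ are new independent uniform bits. Averaging first
over these bits,
\[
  |\E e^{i\langle b,\theta\rangle}|\le\E\prod_l|\cos(X_l/2)|
  \le\E\,\frac{1+\cos^2(X_j/2)}2\le1-\frac1{600}.
\]
The vector $b$ is determined by a seed of $\Oh(\log s)$ bits. We may
assume that their number is even.

\smallskip\noindent{\bf Step 3.} A fixed power of the
Margulis--Gabber--Galil graph~\cite[\S8]{HLW} is an explicit regular graph
of constant degree on the seeds whose walk operator has the form
$W=W_0+W_1$, where $W_0$ is the projection on the constants and
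$\|W_1\|\le1/2400$. Let $\Lambda$ be multiplication by
$e^{i\langle b,\theta\rangle}$. Then $\|\Lambda\|=1$, and Step~2 gives
$\|W_0\Lambda W_0\|\le1-1/600$. Hence
\[
  \|W\Lambda W\|\le\|W_0\Lambda W_0\|+2\|W_1\|\le1-\tfrac1{1200}.
\]
For each walk with $2r$ vertices let $a$ be the sum of the vectors $b$
along it. The mean of $e^{i\langle a,\theta\rangle}$ is the mean value of
the function $(\Lambda W)^{2r}\mathbf 1$, so its modulus is at most
$(1-1/1200)^r$. This is at most $1/R$ for some $r=\Oh(\log R)$. Adding
$2r(t+1)$ to all entries makes them nonnegative and does not change the
modulus.
\end{proof}

\section{The phase Theorem}\label{sec:phase}

\subsection{Graeffe and Pellet}

Put $\ph(\zeta)=\zeta/|\zeta|$ for $\zeta\ne0$, and $\ph(0)=0$. Given
$N\ge1$, set
\[
  \Gamma=\frac1{200N^2},\qquad M=4000N^3,\qquad\tau=2^{-18N},
\]
so that $M\Gamma=20N$. To a list $\zeta_1,\dots,\zeta_N\in\C$ we attach
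numbers $A_j,B_j$, $0\le j\le N$, by
\begin{equation}\label{eq:AB}
  \prod_{i=1}^N\bigl(1+T(\zeta_i^M+U\zeta_i^{M-1})\bigr)
  \equiv\sum_{j=0}^N(A_j+UB_j)T^j \pmod{U^2}.
\end{equation}
This is the tangent Graeffe transform of Malajovich and
Zubelli~\cite{MZ}. If the list is invariant under conjugation, the $A_j$,
the $B_j$ and $\sum\ph(\zeta_i)$ are real.

\begin{theorem}\label{th:phase}
There is a shallow algorithm of size $N^{\Oh(1)}$ which, given the numbers
$A_j,B_j$ of a list invariant under conjugation, returns a rational number
within $1/8$ of $\sum_i\ph(\zeta_i)$.
\end{theorem}

Nothing is assumed about the moduli of the $\zeta_i$ or their mutual
distances. The proof groups the $\zeta_i$ into blocks of nearly equal
modulus, found by a test in the manner of Pellet.

\subsection{Gaps between moduli}

Let $|\zeta_1|\ge\dots\ge|\zeta_{N'}|>0$ be the nonzero members of the
list; the others do not affect~\eqref{eq:AB}. Put
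\[
  r_i=\log|\zeta_i|,\qquad \ell_j=r_1+\dots+r_j,\qquad
  \alpha_j=\frac1M\log|A_j|\in[-\infty,\infty).
\]
The \emph{gap} at $j$ is $\gamma_j=r_j-r_{j+1}$ for $0<j<N'$, and
$\gamma_0=\gamma_{N'}=\infty$. With $\zeta_I=\prod_{i\in I}\zeta_i$ and $I$
ranging over the $j$-subsets of $\{1,\dots,N'\}$,
\[
  A_j=\sum_I\zeta_I^M,\qquad B_j=\sum_I\zeta_I^M\sum_{i\in I}\zeta_i^{-1}.
\]
Thus $A_0=1$, $B_0=0$, $A_{N'}\ne0$, $A_j=0$ for $j>N'$, and
\begin{equation}\label{eq:upper}
  \alpha_j\le\ell_j+N/M\qquad(j\le N').
\end{equation}

\begin{lemma}\label{lem:gap}
If $1\le j\le N'$ and $\gamma_j\ge\Gamma$, then $A_j\neq0$,
$|\alpha_j-\ell_j|\le1/M$, and
\[
  \Bigl|\frac{B_j}{A_j}-\sum_{i\le j}\zeta_i^{-1}\Bigr|
  \le\frac{4N\tau}{|\zeta_j|}.
\]
\end{lemma}

\begin{proof}
Let $I_0=\{1,\dots,j\}$. For $I\ne I_0$ put
$\rho_I=|\zeta_I/\zeta_{I_0}|$. Pair the indices in $I\setminus I_0$ with
those in $I_0\setminus I$. This shows that $\rho_I\le2^{-\Gamma}$, and
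that $\rho_I\le|\zeta_i/\zeta_j|$ for every $i\in I$. There are at most
$2^N$ sets $I$, and $2^N2^{-(M-1)\Gamma}\le\tau$. Therefore
\[
  \Bigl|\frac{A_j}{\zeta_{I_0}^M}-1\Bigr|\le\tau,\qquad
  \Bigl|\frac{B_j}{\zeta_{I_0}^M}-\sum_{i\le j}\zeta_i^{-1}\Bigr|
  \le\frac{N\tau}{|\zeta_j|}.
\]
Since $|\sum_{i\le j}\zeta_i^{-1}|\le N/|\zeta_j|$ and $\tau\le1/2$, the
claims follow.
\end{proof}

Call $j\in\{0,\dots,N\}$ \emph{marked} if $A_j\ne0$ and
\begin{equation}\label{eq:mark}
  |A_j|^{b-a}\ge2^{60N(j-a)(b-j)}\,|A_a|^{b-j}\,|A_b|^{j-a}
  \qquad\mbox{whenever } 0\le a<j<b\le N.
\end{equation}
Clearly $0$ and $N'$ are marked and no $j>N'$ is.

\begin{lemma}\label{lem:mark}
Let $0<j<N'$. If $\gamma_j\ge4\Gamma$, then $j$ is marked. If $j$ is
marked, then $\gamma_j\ge\Gamma$.
\end{lemma}

\begin{proof}
When $A_j\ne0$, condition~\eqref{eq:mark} says that
$\sigma_+-\sigma_-\ge3\Gamma$, where
\[
  \sigma_+=\min_{a<j}\frac{\alpha_j-\alpha_a}{j-a},\qquad
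  \sigma_-=\max_{b>j}\frac{\alpha_b-\alpha_j}{b-j}.
\]
Both are finite because $A_0A_{N'}\ne0$. If $\gamma_j\ge4\Gamma$, then
Lemma~\ref{lem:gap} and~\eqref{eq:upper} give $A_j\neq0$,
$\sigma_+\ge r_j-(N+1)/M$ and $\sigma_-\le r_{j+1}+(N+1)/M$. As
$2(N+1)/M\le\Gamma$, the index $j$ is marked.

Conversely, let $j$ be marked and let
$x\in[\sigma_-+\Gamma,\sigma_+-\Gamma]$. For every $a\ne j$ we have
$\alpha_a-ax\le\alpha_j-jx-\Gamma$. So on the circle $|T|=2^{-Mx}$,
\[
  \sum_{a\ne j}|A_aT^a|\le N2^{-20N}|A_jT^j|<|A_jT^j|.
\]
By Rouch\'e's theorem, $\sum_aA_aT^a=\prod_i(1+T\zeta_i^M)$ has exactly
$j$ zeros inside the circle and none on it. This means that
$r_j>x>r_{j+1}$. It holds for all $x$ in an interval of length at least
$\Gamma$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:phase}}

Let $j'<j$ be consecutive marked indices, and call $\{j'+1,\dots,j\}$ a
\emph{block}. The blocks partition $\{1,\dots,N'\}$. For a block put
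\[
  R=M(j-j'),\qquad\rho=\Bigl|\frac{A_j}{A_{j'}}\Bigr|^{1/R},\qquad
  V=\rho\Bigl(\frac{B_j}{A_j}-\frac{B_{j'}}{A_{j'}}\Bigr).
\]
By Lemma~\ref{lem:mark} the gaps inside the block are smaller than
$4\Gamma$ and those at its ends are at least $\Gamma$. By
Lemma~\ref{lem:gap}, $\log\rho$ is within $2/M$ of the mean of the $r_i$
over the block. So for $i$ in the block,
$|\log\rho-r_i|\le5N\Gamma\le1$, and hence
$\bigl|\rho/|\zeta_i|-1\bigr|\le5N\Gamma$. Now apply Lemma~\ref{lem:gap}
at $j$ and, unless $j'=0$, at $j'$. Since $|\zeta_{j'}|\ge|\zeta_j|$ and
$\rho\le2|\zeta_j|$, we obtain
\[
  \Bigl|V-\sum_{j'<i\le j}\frac{|\zeta_i|}{\zeta_i}\Bigr|
  \le5N\Gamma(j-j')+16N\tau .
\]
In particular $|V|\le2N$. The sum of $|\zeta_i|/\zeta_i$ over all blocks
is the conjugate of the real number $\sum\ph(\zeta_i)$. So the sum of the
numbers $V$ differs from $\sum\ph(\zeta_i)$ by at most
$5N^2\Gamma+16N^2\tau<1/30$.

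It remains to find the blocks and to approximate each $V$ from signs.
Squaring~\eqref{eq:mark} turns it into a polynomial inequality. Put
$C=B_jA_{j'}-B_{j'}A_j$. Then $\sign V=\sign(CA_jA_{j'})$, and for $u>0$,
\begin{equation}\label{eq:V}
  |V|\ge u\iff C^{2R}A_j^2-u^{2R}(A_jA_{j'})^{2R}A_{j'}^2\ge0 .
\end{equation}
Take as tests the $A_j$, the polynomials arising from~\eqref{eq:mark},
and, for all pairs $j'<j$, the polynomial $C$ and those in~\eqref{eq:V}
with $u=c/(16N)$, $1\le c\le32N^2$. These are $N^{\Oh(1)}$ polynomials,
each with a shallow circuit of size $N^{\Oh(1)}$. From their signs a
threshold circuit finds the blocks, finds each $V$ within $1/(16N)$, and
adds the results. The total error is at most $1/30+1/16<1/8$. \qed

\section{Real data}\label{sec:real}

\subsection{Real zeros of monic systems}

For a monic system $g$ and a real polynomial $Q$, the \emph{Tarski query}
is
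\[
  \TaQ(Q,g)=\sum_{\nu:\ z_\nu\in\R^k}\sign Q(z_\nu).
\]

\begin{theorem}\label{th:query}
There is a shallow algorithm of size $(d\Delta)^{\Oh(k^2)}$ which returns
$\TaQ(Q,g)$, given the coefficients of a monic system $g$ of degree $d$ in
$k$ variables and of a polynomial $Q$ of degree at most $\Delta\geq1$.
\end{theorem}

\begin{proof}
Let $N=d^k$. Take $\cA$ from Lemma~\ref{lem:bias} with $s=k(N+1)$ and
$R=8N$, and index the coordinates by pairs $(i,j)$, $1\le i\le k$,
$0\le j\le N$. The following algorithm has an additional input $\e$.

\begin{center}\small
\begin{tabular}{ll}
\multicolumn{2}{l}{{\tt Query}$(g,Q,\e)$}\\[2pt]
(1) & let $P_i(T):=\Nm(T-Y_i)$ and $w_{ij}:=P_i^{(j)}(Y_i)+\e$\\
(2) & for all $a\in\cA$, in parallel\\
    & \quad let $H_a:=Q\prod_{i,j}w_{ij}^{2a_{ij}}$\\
    & \quad read the $A_j,B_j$ from
      $\Nm\bigl(1+T(H_a^M+UH_a^{M-1})\bigr)$\\
    & \quad let $S_a$ be the output of Theorem~\ref{th:phase} on these\\
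(3) & return the integer nearest to the mean of the $S_a$
\end{tabular}
\end{center}

Every polynomial whose norm is taken has degree $(d\Delta)^{\Oh(k)}$ in
$Y$. By Lemmas~\ref{lem:coef} and~\ref{lem:norm} the algorithm is shallow
of size $(d\Delta)^{\Oh(k^2)}$. By Lemma~\ref{lem:lim} it suffices to show
that it is correct for all small $\e>0$.

For such $\e$, no $w_{ij}$ vanishes at a zero $z$ of $g$. Let
$\theta_{ij}(z)\in[-\pi,\pi]$ be the argument of $w_{ij}(z)^2$. Then
\[
  \ph H_a(z)=\ph Q(z)\cdot e^{i\langle a,\theta(z)\rangle}.
\]
The $P_i$ are real polynomials. So if $z$ is real, then $\theta(z)=0$ and
$\ph H_a(z)=\sign Q(z)$ for all $a$. If $z$ is not real, one of its
coordinates is a nonreal zero of the corresponding $P_i$. The strict
inequality in Lemma~\ref{lem:sector} survives the addition of a small
$\e$, so $|\theta_{ij}(z)|>2\arctan\frac13>\frac12$ for some $(i,j)$. By
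Lemma~\ref{lem:bias}, the mean of $\ph H_a(z)$ over $\cA$ then has modulus
at most $1/(8N)$. Summing over the zeros,
\begin{equation}\label{eq:formula}
  \Bigl|\TaQ(Q,g)-\frac1{|\cA|}\sum_{a\in\cA}\sum_{\nu=1}^N
  \ph H_a(z_\nu)\Bigr|\le\frac18 .
\end{equation}
The list $(H_a(z_\nu))_\nu$ is invariant under conjugation, so $S_a$ is
within $1/8$ of the inner sum. The mean of the $S_a$ is thus within $1/4$
of the integer $\TaQ(Q,g)$.
\end{proof}

\subsection{Sign vectors}

A \emph{sign vector} of $Q_1,\dots,Q_s\in\R[Y]$ is a vector
$(\sign Q_j(y))_j$ with $y\in\R^k$. It is \emph{strict} if no entry is
zero. An algorithm \emph{lists} a set of vectors if it outputs a table in
which certain rows are flagged, and these rows are exactly the members of
the set, possibly repeated. The perturbations in this subsection are those
of the critical point method~\cite{GV,Ren,BPR}. Sign determination from
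Tarski queries goes back to~\cite{BKR}; we replace its recursion by
hashing.

\begin{lemma}\label{lem:strict}
There is a shallow algorithm of size $(sd)^{\Oh(k^2)}$ which, given the
coefficients of $G_1,\dots,G_s\in\R[Y]$ of degree at most $d\ge2$, lists
their strict sign vectors.
\end{lemma}

\begin{proof}
Let $\Pi=G_1\cdots G_s$ and, for a new input $\lambda$, let
\[
  E=\lambda\Pi^2-\frac1{2sd+2}\sum_iY_i^{2sd+2}.
\]
The equations $\nabla E=0$ form a monic system $g$ of degree $2sd+1$. Let
$N=(2sd+1)^k$, and let $Z$ be the list of real zeros of $g$ at which
$\Pi\ne0$.

For large $\lambda$, every strict sign vector is taken at a point of $Z$.
Indeed, let $\Pi(y_0)\ne0$ and let $\lambda$ be so large that $E(y_0)>0$.
The set $\{E\ge E(y_0)\}$ is compact and misses $\{\Pi=0\}$. Hence its
part with the same sign vector as $y_0$ is compact. A maximum of $E$ on
that part is a local maximum of $E$, and so lies in $Z$.

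By Lemma~\ref{lem:lim} it remains to list the sign vectors on $Z$. Let $t$
be least with $2^t>sN$, and identify $\F_{2^t}$ with $\F_2^t$. For
$\alpha,c\in\F_{2^t}$ and $z\in Z$ put
\[
  h_\alpha(z)=\sum_{j:\,G_j(z)<0}\alpha^j,\qquad
  G_{\alpha,c}=\Pi^2\prod_{j:\,\langle c,\alpha^j\rangle=1}G_j .
\]
The sign of $G_{\alpha,c}$ is $(-1)^{\langle c,h_\alpha(z)\rangle}$ at
$z\in Z$, and $0$ at the other real zeros of $g$. With $G_0=1$, Fourier
inversion gives, for $v\in\F_2^t$ and $0\le j\le s$,
\[
  n_j(\alpha,v):=2^{-t}\sum_c(-1)^{\langle c,v\rangle}
  \TaQ(G_jG_{\alpha,c},g)
  =\sum_{z\in Z:\ h_\alpha(z)=v}\sign G_j(z).
\]
These numbers are computed by Theorem~\ref{th:query}. The row $(\alpha,v)$
of the table is $(\sign n_j(\alpha,v))_{1\le j\le s}$. We flag it if
$n_0(\alpha,v)>0$ and $|n_j(\alpha,v)|=n_0(\alpha,v)$ for all $j$.

A row is flagged exactly when the points $z\in Z$ with $h_\alpha(z)=v$
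exist and share one sign vector, and then the row is that vector. If
$z,z'\in Z$ have different sign vectors, $h_\alpha(z)-h_\alpha(z')$ is a
nonzero polynomial in $\alpha$ of degree at most $s$. As $2^t>sN$, for
each $z$ some $\alpha$ separates $z$ from all such $z'$. So the sign
vector of $z$ appears in a flagged row.
\end{proof}

\begin{theorem}\label{th:list}
There is a shallow algorithm of size $(sd)^{\Oh(k^2)}$ which, given the
coefficients of $Q_1,\dots,Q_s\in\R[Y]$ of degree at most $d\ge2$, lists
all their sign vectors.
\end{theorem}

\begin{proof}
For $\sigma\in\{-1,0,1\}^s$ and $0<\delta<\beta$ consider the system
\begin{equation}\label{eq:relax}
  \beta\|y\|^2<1,\qquad
  \sigma_jQ_j(y)>\beta\ \ (\sigma_j\ne0),\qquad
  |Q_j(y)|<\delta\ \ (\sigma_j=0).
\end{equation}
Apply Lemma~\ref{lem:strict} to the polynomials $1-\beta\|Y\|^2$,
$Q_j\pm\beta$ and $Q_j\pm\delta$. Keep the flagged rows which
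imply~\eqref{eq:relax} for some $\sigma$, and replace each by this
$\sigma$, which is unique.

If $\sigma$ is the sign vector at $y$, then for all small $\beta$ and all
$\delta<\beta$ the point $y$ satisfies~\eqref{eq:relax} and annihilates
none of the new polynomials. So $\sigma$ is listed. If $\sigma$ is not a
sign vector, then for each $\beta$ the system has no solution for small
$\delta$, since a limit of solutions as $\delta\to0$ would have sign
vector $\sigma$. Apply Lemma~\ref{lem:lim} first to $\delta$ and then to
$\beta$.
\end{proof}

\subsection{The counting algorithm}

\begin{theorem}\label{th:count}
Let $\Psi:\{-1,0,1\}^s\to\{0,1\}$ be computed by a shallow threshold
circuit of size $L$. There is a shallow algorithm of size
$L^{\Oh(1)}(sd)^{\Oh(k^2)}$ which, given $Q_1,\dots,Q_s$ as in
Theorem~\ref{th:list}, returns the cardinality in $\N\cup\{\infty\}$ of
\[
  S=\{y\in\R^k\mid\Psi(\sign Q_1(y),\dots,\sign Q_s(y))=1\}.
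\]
\end{theorem}

\begin{proof}
The sets on which the sign vector takes a given value have, together, at
most $K=(10sd)^k$ connected components~\cite[Ch.~7]{BPR}. So $|S|\le K$ if
$S$ is finite. Let $\ell_c(y)=\sum_ic^{i-1}y_i$ for $1\le c\le kK^2$. Two
distinct points have the same image under at most $k-1$ of these forms, so
if $S$ is finite, some $\ell_c$ is injective on $S$. The forms
$\ell_1,\dots,\ell_k$ are linearly independent, so if $S$ is infinite,
some $\ell_c(S)$ is infinite. In both cases $|S|=\max_c|\ell_c(S)|$. We
treat all $c$ in parallel.

For a new real input $T$, list the sign vectors of
$Q_1,\dots,Q_s,\ell_c-T$ and apply $\Psi$ to the rows with last entry
zero. This is a shallow algorithm deciding whether $T\in\ell_c(S)$. Regard
its tests as polynomials in $T$, and let $\mathcal P$ consist of them and
all their derivatives. Their number and degrees are $(sd)^{\Oh(k^2)}$, and
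their coefficients are given by Lemma~\ref{lem:coef}. List the sign
vectors of $\mathcal P$ by Theorem~\ref{th:list} in one variable, and
remove repetitions.

By Thom's lemma~\cite{BPR}, each of these vectors is taken on a single
point or on an open interval. It is taken on a point exactly when it has a
zero entry at a polynomial which does not vanish identically, that is, at
a position where some other listed vector is nonzero. The threshold stage
of the algorithm for $\ell_c(S)$, run on each vector, tells which of these
points and intervals lie in $\ell_c(S)$. If an interval does, then
$|\ell_c(S)|=\infty$. Otherwise $|\ell_c(S)|$ is the number of accepted
vectors.
\end{proof}

Since the output of this construction is again a shallow algorithm, it can
be iterated.

\begin{corollary}\label{cor:closure}
If a predicate $\varphi(x,y)$ on $\R^m\times\R^k$ is decided by a shallow
algorithm of size $L$, then $|\{y\mid\varphi(x,y)\}|$ is computed from $x$
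by a shallow algorithm of size $L^{\Oh(k^2)}$. In particular, so are the
predicates $\exists y\,\varphi(x,y)$ and $\forall y\,\varphi(x,y)$.
\end{corollary}

\begin{proof}
Expand the tests in $y$ by Lemma~\ref{lem:coef} and apply
Theorem~\ref{th:count}, with $\Psi$ the threshold stage of the given
algorithm. For the universal quantifier use $\neg\varphi$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}(1--2)}

\noindent{\bf Proof of Part (1)}\quad
Apply Theorem~\ref{th:count} to $f_1,\dots,f_n,\|Y\|^2-1$, with $\Psi$
accepting only the zero vector, and halve the result. Here $s=k=n+1$ and
$d=\bD$. A sum, product or majority of at most $L$ terms can be computed
in depth $\Oh(\log L)$ with bounded fan-in, which gives the parallel time.
\qed

\medskip\noindent{\bf Proof of Part (2)}\quad
Fix $\omega\ge0$ and consider formulas
\begin{equation}\label{eq:normal}
  \mathsf Q_1y^{1}\cdots\mathsf Q_\omega y^{\omega}\ \
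  \Psi\bigl(\sign q_1(y^0,\dots,y^\omega),\dots,
  \sign q_s(y^0,\dots,y^\omega)\bigr).
\end{equation}
Here the $\mathsf Q_i$ are quantifiers, the $q_j$ have degree at most $2$,
and $\Psi$ is a Boolean formula. Let $m$ bound $s$, the number of
variables and the length of a binary code of $\Psi$. Take as inputs the
coefficients of the $q_j$ and the bits of this code. The quantifier-free
part is then decided by a shallow algorithm of size $2^{\Oh(m)}$: its
tests are the $q_j$ and the bits of the code, and its threshold stage is a
truth table, whose entries are computable in time $m^{\Oh(1)}$. At most
$\omega+1$ applications of Corollary~\ref{cor:closure} give a shallow
algorithm of size $2^{m^{\Oh(1)}}$ which returns the number of $y^0$
satisfying~\eqref{eq:normal}, or the truth value if there is no $y^0$.

A polynomial time computation over $\R$ is described by a quantifier-free
formula with quadratic atoms, constructible in polynomial time, in which
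the auxiliary variables are uniquely determined~\cite{BCSS,BC}. Hence a
function in $\CPR$ counts the solutions of a formula~\eqref{eq:normal}
with $\omega=0$, and a set in $\PHR$ is defined by a
sentence~\eqref{eq:normal} with fixed $\omega$. In both cases the
coefficients of the $q_j$ are polynomials of degree at most $2$ in the
input and the machine constants. \qed

\section{Integer data and the permanent}\label{sec:int}

\subsection{Proof of Theorem~\ref{th:main}(3)}

The polynomials in the formula may be given by their coefficients or by
arithmetic circuits. Introduce one variable and one quadratic equation for
each arithmetic operation. Add these variables to the innermost block, or
to the free variables if there is no block. The equations are joined to
the formula by a conjunction, or by an implication if that block is
universal. This gives, in polynomial time, a formula~\eqref{eq:normal}
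with integer coefficients and the same truth value or number of solutions.
Run on it the shallow algorithm of size $2^{m^{\Oh(1)}}$ constructed
above. By (F1) its arithmetic stage can be replaced by a shallow threshold
circuit of size $2^{m^{\Oh(1)}}$. Now apply (F2). \qed

\subsection{Locating a point by few tests}

A shallow algorithm of exponential size makes exponentially many tests. We
now show that polynomially many tests, chosen adaptively, are enough, at
the price of using larger polynomials. The scheme follows
Grigoriev~\cite{Gri} and Koiran and Perifel~\cite{KP09}. What
Theorem~\ref{th:list} adds is that it can be carried out in $\CH$ instead
of polynomial space.

Call a family of integer polynomials in $m$ variables, indexed by strings
of length $m^{\Oh(1)}$, \emph{explicit} if the degrees and the bit lengths
of the coefficients are $2^{m^{\Oh(1)}}$, and the sign and any given bit
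of any given coefficient are computable in $\CH$.

\begin{proposition}\label{prop:locate}
Let $\Phi$ be a function on $\R^m$, with values of length $m^{\Oh(1)}$,
computed by a shallow algorithm of size $2^{m^{\Oh(1)}}$. Then $\Phi(x)$
can be computed in polynomial time with an oracle in $\CH$ and an oracle
for the signs at $x$ of the members of an explicit family.
\end{proposition}

\begin{proof}
In this proof ``computable'' means computable by a shallow threshold
circuit of size $2^{m^{\Oh(1)}}$. By (F2), this implies computable in
$\CH$.

Let $p_1,\dots,p_L$ be the tests. Their coefficients are computable by
Lemma~\ref{lem:coef} and (F1). After multiplying each $p_j$ by a positive
integer we may assume that they are integers. Apply Theorem~\ref{th:list}
to $p_1,\dots,p_L$, with $k=m$. By (F1), a table
$\sigma^1,\dots,\sigma^R$ whose rows are exactly the sign vectors of the
tests is computable. Sort it so that the sets
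$Z_i=\{j\mid\sigma^i_j=0\}$ have nonincreasing cardinality, and put
\[
  u_i=\prod_{i'\le i}\ \sum_{j\in Z_{i'}}p_j^2 .
\]
Given $x$, binary search finds the least $i$ with $u_i(x)=0$, using
$\Oh(\log R)$ signs. It is the least $i$ such that $Z_i$ is contained in
$Z(x)=\{j\mid p_j(x)=0\}$. Some row has zero set $Z(x)$, so the ordering
forces $Z_i=Z(x)$.

Let $t$ be least with $2^t>LR^2$. As in Lemma~\ref{lem:strict}, there is
$\alpha\in\F_{2^t}$ such that $h(\sigma)=\sum_{j:\,\sigma_j<0}\alpha^j$
takes different values on rows with different sets of negative entries.
The first such $\alpha$ is computable. For $l\le t$ let $v_{i,l}$ be the
product of those $p_j$, $j\notin Z_i$, for which the $l$-th coordinate of
$\alpha^j\in\F_2^t$ is $1$. The signs of $v_{i,1}(x),\dots,v_{i,t}(x)$
give the value of $h$ at the sign vector of $x$. This value and the index
$i$ identify the vector in the table, and so determine $\Phi(x)$ by a
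computable function.

Finally, the $u_i$ and the $v_{i,l}$ are obtained from the $p_j$ by
shallow arithmetic circuits with computable $0$--$1$ inputs, which select
the terms and the factors. By Lemma~\ref{lem:coef} and (F1) they form an
explicit family.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}(4)}

The function $2\#_\R(f)$ belongs to $\CPR$. So by part (2) and
Proposition~\ref{prop:locate} it suffices to simulate the two oracles in
that proposition. The argument for this is that of
B\"urgisser~\cite{Bu09} and Koiran and Perifel~\cite{KP11}, which we
recall.

A constant-free circuit for the permanent of order $r$ can be evaluated
modulo $2^{r^2}$ on $0$--$1$ matrices. The hypothesis therefore gives
$\mathrm{PP}\subseteq\mathrm P/\mathrm{poly}$ and, by induction on the
level, $\CH\subseteq\mathrm P/\mathrm{poly}$. This takes care of the first
oracle.

Let $(F_w)$ be an explicit family, and write
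\[
  F_w=\sum_{\gamma,b}\chi(w,\gamma,b)\,2^bX^\gamma,
  \qquad\chi(w,\gamma,b)\in\{-1,0,1\},
\]
where $b$ and the exponents $\gamma_j$ have polynomially many bits and
$\chi$ is computable in $\CH$. Then $\chi$ has a Boolean circuit of
polynomial size. Let $e$ be a vector of variables for the bits of $\gamma$
and $b$ and for the values of the gates of this circuit. Let $G(e,w,Z)$ be
the product of the following factors:
\begin{itemize}
\item for each gate, a polynomial equal to $1$ if the value of the gate is
consistent with its inputs and to $0$ otherwise;
\item a polynomial in the output gates equal to $\chi$;
\item for each bit $e_l$ of $\gamma$ or $b$, the factor $1+e_l(Z_l-1)$,
where $Z_l$ is a new variable.
\end{itemize}
Then $G$ has a constant-free formula of polynomial size. For a Boolean
vector $w$, the sum of $G$ over all Boolean $e$ becomes $F_w$ when each
$Z_l$ is replaced by the appropriate power $X_j^{2^r}$ or $2^{2^r}$. These
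powers are computed by repeated squaring.

Valiant's construction~\cite{Val}, in the constant-free form
of~\cite{Koi,Bu09}, produces in polynomial time from the formula for $G$ a
matrix $\mathbf A$ and an integer $c\geq0$ with
$\Per\mathbf A=2^c\sum_eG$. The entries of $\mathbf A$ are small integers
and small integer multiples of the variables $w$ and $Z$. Hence a single
constant-free circuit of polynomial size computes $2^cF_w(x)$ from $w$ and
$x$. One sign gate then answers a query to the second oracle. This proves
the first assertion.

If the circuits for the permanent are constructible in polynomial time,
the same reasoning gives $\CH=\mathrm P$. The circuit for $\chi$, the
matrix $\mathbf A$ and the circuit for its permanent are then
constructible in polynomial time. So a machine over $\R$ simulates both
oracles in polynomial time. \qed

\begin{remark}
The absence of constants was used only to obtain
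$\mathrm{PP}\subseteq\mathrm P/\mathrm{poly}$. Under the generalized
Riemann hypothesis this inclusion already follows from
$\mathrm{VP}=\mathrm{VNP}$ over $\R$~\cite{Bu00}. Under that hypothesis,
therefore, a superpolynomial lower bound for counting real zeros by
algebraic circuits with arbitrary real constants implies Valiant's
conjecture over $\R$.
\end{remark}

\end{document}
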